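\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\title{Fiber surfaces from a common Reeb flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newcommand{\OB}{\mathcal O}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that two open books of a closed oriented $3$-manifold support the same contact structure if and only if, after an isotopy, their pages are global surfaces of section for one Reeb flow. No stabilization is needed. As an application, we read from the state graphs when two fibered state surfaces share a flow.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, oriented $3$-manifold. An \textit{open book} $\OB=(B,\theta)$ consists of a link $B$, the \textit{binding}, and a fibration $\theta\colon M-B\to\mathbb R/2\pi\mathbb Z$ which is an angular coordinate near $B$. The closures of the fibers are the \textit{pages}, or \textit{fiber surfaces}, and $B$ is oriented as their boundary. Two questions have guided the subject: which surfaces are fibers, and how two fibers in the same manifold are related.

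For the first question the basic tools are due to Stallings \cite{St} and Gabai \cite{Ga}. Futer--Kalfagianni--Purcell \cite{FKP} and Gir\~ao--Nogueira--Salgueiro \cite{GNS} answered it for the surfaces of homogeneous and of alternating Kauffman states, respectively. In both cases the fibers are plumbings of Hopf bands. Plumbing also governs the second question. Giroux--Goodman \cite{GG} proved Harer's conjecture that any two fibers in $S^3$ are related by plumbing and deplumbing Hopf bands. Every open book supports a contact structure \cite{TW}, unique up to isotopy, and Giroux \cite{Gi} showed that this structure is exactly what survives the plumbing of positive Hopf bands (Theorem \ref{giroux} below).

These theorems compare two fibers by changing them. One can instead keep both and ask how they fit together. Thurston \cite{Th} and Fried \cite{Fr} studied the fibrations transverse to a given flow, and Ghys \cite{Gh} found flows on $S^3$ in which every finite set of periodic orbits binds an open book. Starting from the fibers, Rudolph \cite{Ru} and Morton--Rampichini \cite{MR} considered pairs in which each binding is a closed braid for the other open book. Recently Bode \cite{Bo} and Bode--Hsueh \cite{BH} constructed such pairs in $S^3$ when one binding is the unknot and the other has braid index at most three, or has a fiber given by Seifert's algorithm. This paper deals with the following stronger condition, for arbitrary pairs in arbitrary manifolds.

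\begin{defn}
A vector field $X$ is \textit{adapted} to $(B,\theta)$ if it is positively tangent to $B$ and $d\theta(X)$ has a positive lower bound on $M-B$. Two open books \textit{share a flow} if, after an isotopy of one of them, their bindings are disjoint and some vector field is adapted to both. They \textit{share a Reeb flow} if this field can be taken to be the Reeb field of a positive contact form.
\end{defn}

For an adapted field the binding consists of periodic orbits and each page is a global surface of section. Recall that an open book \textit{supports} $\ker\alpha$ when the Reeb field of $\alpha$ is adapted to it. Our main result is the following.

\begin{thm}\label{main}
For two open books $\OB_1$ and $\OB_2$ of $M$ the following are equivalent.
\begin{itemize}
\item[(1)] They support isotopic contact structures.
\item[(2)] They share a Reeb flow.
\item[(3)] They share a flow.
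\end{itemize}
\end{thm}

Thus sharing a flow is an equivalence relation, and its classes are the contact structures on $M$. It also follows that any two fibers for the same contact structure, each punctured by the other's boundary, lie over a single fibered face of the Thurston norm ball of a link exterior. The main content is that (1) implies (2). That (3) implies (1) is in the spirit of work of Baker--Etnyre--Van Horn-Morris \cite{BEV}.

In $S^3$ the criterion is explicit.

\begin{cor}\label{sphere}
Two fibered links in $S^3$ share a Reeb flow if and only if both are strongly quasipositive, or neither is and their plane fields have the same Hopf invariant.
\end{cor}

For state surfaces it can be read from the diagram. Let $\sigma$ be a Kauffman state whose reduced graph $G'_\sigma$, in the sense of \cite{GNS}, is a tree. Then the state surface $S_\sigma$ is a fiber, and all the fibers found in \cite{FKP,GNS} are of this kind. Orient the link as $\partial S_\sigma$. Let $b(\sigma)$ be the number of negative crossings minus the number of edges of $G'_\sigma$ that come from negative crossings.

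\begin{cor}\label{states}
If $G'_\sigma$ and $G'_{\sigma'}$ are trees, then $S_\sigma$ and $S_{\sigma'}$ share a Reeb flow if and only if $b(\sigma)=b(\sigma')$.
\end{cor}

For example, the figure eight knot and the negative Hopf link share a Reeb flow, while the two trefoils share no flow.

In section \ref{covers} we describe pairs of open books by branched covers of $S^3$, and we show that one member of such a pair can be stabilized at will. The difficulty is to remove Hopf bands. This is done in section \ref{flow}, by following the orbits that pass through the bands and catching them with extra disks. In section \ref{proof} we prove Theorem \ref{main} and its corollaries.

\section{Pairs of fibers from branched covers}\label{covers}

A \textit{positive stabilization} of an open book is the result of successively plumbing positive Hopf bands. We use the following two theorems. Complete proofs of the first are in \cite{BHH,LV}.

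\begin{thm}[Giroux \cite{Gi}]\label{giroux}
Two open books of $M$ support isotopic contact structures if and only if they have isotopic positive stabilizations.
\end{thm}

\begin{thm}[Montesinos--Morton \cite{MM}]\label{mm}
Every compact connected oriented surface $\Sigma$ with nonempty boundary has a simple branched cover $\Sigma\to D^2$ such that each diffeomorphism of $\Sigma$ fixing $\partial\Sigma$ is isotopic, relative to $\partial\Sigma$, to the lift of a braid.
\end{thm}

Write $S^3\subset\mathbb C^2$ with coordinates $(u,v)$, and put
$$t=\arg u,\qquad s=\arg v,\qquad \rho=|v|.$$
Then $t$ and $s$ are open books with disk pages and bindings $A_1=\{\rho=1\}$ and $A_2=\{\rho=0\}$. On each page of $t$ we have polar coordinates $(\rho,s)$. Covers of the following kind go back to \cite{MM}; see also \cite{Ru,Bo}.

\begin{defn}
A \textit{monotone cover} is an orientation preserving branched cover $\Phi\colon M\to S^3$, of local degree two along its ramification link $C$, such that $\Phi(C)$ misses $A_1\cup A_2$ and both $t$ and $s$ have positive derivative along $C$. It \textit{realizes} $(\OB_1,\OB_2)$ if the pullbacks of $t$ and $s$ are isotopic to $\OB_1$ and $\OB_2$.
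\end{defn}

We keep the names $t,s,\rho$ for the pullbacks. We write $B_i=\Phi^{-1}(A_i)$, and $\Sigma_t$ for the pages of the first open book. We do not require $\Phi$ to be injective on $C$, although a small perturbation achieves this.

A \textit{ray} is a path along which $t$ and $s$ are constant. It is \textit{outward} if $\rho$ increases and \textit{inward} if $\rho$ decreases. Two rays of each kind start at every point of $C$. Such a ray is \textit{free} if it reaches $B_1\cup B_2$ without meeting $C$ again. When both outward rays from a point of $C$ are free, their union is a properly embedded arc in a page $\Sigma_t$, which we call a \textit{cocore}.

\begin{rem}\label{push}
Suppose that an arc of $\Phi(C)$ is pushed across an embedded disk, and that the two lifts of the disk starting from this arc meet $C$ nowhere else. A neighborhood of the lifts is a ball which double covers a neighborhood of the disk, so we obtain a new cover with the same domain. If the disk misses $A_1$ and $t$ stays nondecreasing along $C$ during the push, then the first open book changes only by an isotopy. The same holds for $A_2$, $s$ and the second open book. Curves on which $t$ or $s$ is nondecreasing and nonconstant are understood to be perturbed so that it increases strictly.
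\end{rem}

\begin{lem}\label{base}
For every open book $\OB$, the pair $(\OB,\OB)$ is realized by a monotone cover.
\end{lem}

\begin{proof}
By Theorem \ref{mm}, $\OB$ is the pullback of $t$ by a simple cover branched over a closed braid with axis $A_1$. Isotope the braid until it is $C^1$-close to a multiple of the circle $\{u=v\}$. The functions $(u+v)+e^{i\tau}(u-v)$, for $0\le\tau\le\pi$, all agree on this circle, so their arguments increase along the braid. These arguments pull back to a family of open books which starts at $t$ and ends at $s$.
\end{proof}

Suppose that a point of $C$ lies on a cocore $\kappa$. Push a short arc of $\Phi(C)$ outward along the ray and across $A_1$, so that it runs once around $A_1$ in the direction of increasing $t$. We call this a \textit{turn}. The new cover is monotone, and its second open book is unchanged by Remark \ref{push}. For the first open book a turn is a positive Markov move. The page gains a band joining the ends of $\kappa$, and the monodromy gains a positive twist about the union of $\kappa$ with the core of the band. So a turn plumbs a positive Hopf band along $\kappa$, as observed in \cite{MM}.

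\begin{defn}
A \textit{basket} on $\OB$ is an open book obtained by plumbing positive Hopf bands along arcs which lie in distinct pages of $\OB$ and have distinct endpoints.
\end{defn}

Turns made at several generic points of the same cover produce a basket.

\begin{lem}\label{basket}
If $(\OB_1,\OB_2)$ is realized by a monotone cover, then some positive stabilization of $\OB_1$ is a basket on $\OB_2$.
\end{lem}

\begin{proof}
Take $\Phi(C)$ embedded and generic, and view it as a motion of points in the $u$-disk with time $s$. The points move counterclockwise about the center, which is $A_1$. A turn inserts a small counterclockwise loop around the center, reached along a radius.

Whenever a point crosses the radius $t=0$, write the crossing as a path around the other side of the center followed by such a loop. Apart from these loops, the motion now takes place in the disk slit along $t=0$. Shrink the slit disk to a small round disk $\Delta$ away from the center. Each loop can still be made along a radius, if we first move its point to the edge of $\Delta$ and afterwards move it back.

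Now return to the original cover and make a turn at each of the points, at moments close to $s=0$. This positively stabilizes $\OB_1$. Taken in the appropriate cyclic order, the product of these loops is the motion that carries $\Delta$ once around the center. Spread that motion uniformly over the circle. If we omit the loops of the previous paragraph, we obtain a cover as in the proof of Lemma \ref{base}. Its second open book is $\OB_2$, hence so is its first. The omitted loops are turns on this cover, so they produce a basket on $\OB_2$. All our isotopies took place in the complement of $A_1$, and so this basket is the stabilization of $\OB_1$ just constructed.
\end{proof}

Our next goal is to turn prescribed arcs into cocores, during prescribed and overlapping intervals of $t$.

\begin{defn}
A \textit{staircase} is an oriented, properly embedded arc in $\Sigma_\tau-(C\cup B_2)$ made alternately of ray segments and of short arcs with $\rho$ constant. It begins and ends with ray segments, and $s$ increases along the last of the short arcs. For $t$ near $\tau$ the same path in the coordinates $(\rho,s)$ lifts to a nearby staircase in $\Sigma_t$. A \textit{row} is the union of these staircases over a short interval, its \textit{lifetime}. The short arcs sweep out the \textit{plates} of the row, and the ray segments sweep out its \textit{strips}.
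\end{defn}

Every properly embedded arc in a page can be approximated by an isotopic staircase with the same endpoints. A row has an initial point and a final point on $B_1$.

Let $R_1,\dots,R_N$ be rows, and let $s_i$ be the value of $s$ on the last strip of $R_i$. Fix real numbers $c_i$. For small $\ve>0$, let $R_i^\ve$ be obtained by making the last plate end along $s=s_i+\ve(t-c_i)$ and moving the last strip accordingly.

\begin{prop}\label{rows}
Suppose that the initial points of the rows are distinct from each other and from the final points. Suppose that the $R_i$ are disjoint except that their last strips may overlap, and that the $R_i^\ve$ are disjoint for all small $\ve>0$. Let $I_i$ be a compact interval in the interior of the lifetime of $R_i$.

Then for all small $\ve>0$ there is a monotone cover realizing the same pair, with cocores $\kappa_i(t)\subset\Sigma_t$, $t\in I_i$, along which $s=s_i+\ve(t-c_i)$. Under an identification of the first open books, the $\kappa_i(t)$ are simultaneously isotopic to the arcs $R_i^\ve\cap\Sigma_t$. The new binding is the old $B_1$ with an arc inserted at each initial point, and $\kappa_i(t)$ runs from the $i$-th inserted arc to the final point of $R_i^\ve\cap\Sigma_t$.
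\end{prop}

\begin{proof}
We cover the plates with overlapping cells, attach a new sheet of the cover along each cell, and restore monotonicity by Alexander's trick.

\textit{Cells.} A \textit{cell} is a disk $Q$ with $\rho$ constant which $(t,s)$ maps homeomorphically onto a small trapezoid. The trapezoid has two horizontal sides $t=\mathrm{const}$, a side $s=\mathrm{const}$ called the \textit{root}, and a side with $ds/dt>0$ called the \textit{tip}. The longer horizontal side is the \textit{hem}. It is the upper side if $s$ is larger on the tip than on the root, and the lower side otherwise. Orient $\partial Q$ so that $t$ increases along the tip. Then $t$ decreases only along the root, and $s$ decreases only along the hem. We may enlarge a cell by a \textit{flange}, made of the outward rays from the tip up to a fixed radius. The tip is then the outer edge of the flange.

To \textit{attach} a cell, cut the cover along $Q$, cut a new copy $S_Q$ of $S^3$ along $\Phi(Q)$, and glue crosswise. This is a connected sum with $S^3$, and it adds $\partial Q$ to the ramification link.

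\textit{Covering the plates.} We may assume that all plates have different radii. The lifetime of $R_i$ has a margin above $I_i$ and a margin below it. Divide both margins among the plates of $R_i$, giving later plates the parts closer to $I_i$. We treat the plates of all the rows together, in order of increasing radius.

Let $\Pi$ be the next plate. In the $(t,s)$-torus draw a generic segment $\gamma$ of negative slope over the $s$-range of $\Pi$. Place it in the upper margin of $\Pi$ if $s$ increases along $\Pi$, and in the lower margin otherwise. The \textit{obstacles} are the images in the torus of $C$ and of the tips already built, except for the last tip of each row. They have positive slope, so they cross $\gamma$ in finitely many points. Approximate $\gamma$ by a path of horizontal and vertical steps which meets the obstacles only inside its vertical steps. Lengthen the horizontal steps slightly, so that consecutive ones overlap in $s$ and still miss the obstacles.

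These steps are the hems of a sequence of cells, each running from root to tip in the direction of the row. Put their other horizontal sides in the opposite margin, so that the $t$-ranges strictly shrink along the row. All horizontal sides are given different values of $t$. Take $ds/dt$ on the tips so small that each cell overlaps the root of the next, and give the cells very slightly decreasing radii. Then the outward rays from the root of each of these cells, after the first, meet the preceding cell at once. Attach the cells.

Consecutive plates $\Pi$, $\Pi'$ of a row are joined as follows.
\begin{itemize}
\item[Case 1.] $\Pi'$ has the smaller radius. The first root of $\Pi'$ lies on the strip between them, and the last cell of $\Pi$ is prolonged slightly past this strip. The outward rays from that root follow the strip and meet this cell.
\item[Case 2.] $\Pi'$ has the larger radius. The last cell $Q$ of $\Pi$ is given a flange, which follows the strip to a radius slightly beyond that of $\Pi'$. When we come to $\Pi'$, we first prolong it slightly backward through the flange, past the whole $s$-range of the tip of $Q$. Thus $\Pi'$ is a rectangle in the cover already built, and its first root lies in $S_Q$.
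\end{itemize}
The first root of a row lies on its first strip. The last tip of $R_i$ is placed along $s=s_i+\ve(t-c_i)$. The last tips are not obstacles and the segments $\gamma$ end off the obstacles, so $\ve$ can be chosen after everything else.

\textit{Free rays.} In the resulting cover, the outward rays from the roots and from the last tips are free. Indeed, for a cell $Q$, one of the two rays stays in $S_Q$, where any other ramification lies next to the flange. The second ray follows a strip to $B_1$, or it enters the sheet of the preceding cell, or it starts in that sheet. In the last two cases it continues in that sheet to the binding.

The inward rays from the hems are free too. They cannot meet a root or a last tip, by what we just proved. They miss the horizontal sides of other cells, and all later cells of the same plate, because of their value of $t$. Any other ramification of smaller radius projects to an obstacle.

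\textit{Alexander's trick.} Push each root along its outward rays and across $A_1$. Push each hem along its inward rays and across $A_2$. Since all these rays are free, the lifted disks do not interfere with each other or with the outward rays from the last tips. Now $t$ and $s$ are nondecreasing along every new ramification curve, and each increases by $2\pi$. After a perturbation, which keeps the last tips fixed over the $I_i$, we have a monotone cover. The cocores $\kappa_i(t)$ are those at the last tips.

\textit{The first open book.} Undo the pushes of the hems. By Remark \ref{push} this does not change the first open book. Let $Q$ be the last cell of a row. Its ramification curve bounds the disk made of $Q$, the outward rays from its root, and a small meridian disk of the binding. This disk meets each page in an arc starting at one point of the binding. It meets no other ramification, and neither does $S_Q$. Shrink the curve along these arcs to a small meridian. The sheet $S_Q$ now only adds a small disk along the boundary of each page, and we may discard it. Continue backward along each row until all the cells are gone. This shows that the first open book is the original one. It also carries $\kappa_i(t)$ to $R_i^\ve\cap\Sigma_t$ and gives the description of the binding.

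\textit{The second open book.} Undo instead the pushes of the roots, which does not change the second open book. This time remove the cells in order of decreasing radius. When we reach $Q$, all the ramification that entered $S_Q$ has been removed, since it came from cells of larger radius. Retract the flange, if there is one. The curve now bounds the disk made of $Q$, the inward rays from its hem, and a small meridian disk of $B_2$. The hem spans the whole $s$-range of $Q$, so this disk meets each page of $s$ in an arc starting at one point of $B_2$. We shrink the curve and discard $S_Q$ as before.
\end{proof}

\begin{cor}\label{stab}
If $(\OB_1,\OB_2)$ is realized by a monotone cover, then so is $(\OB_1^+,\OB_2)$ for every positive stabilization $\OB_1^+$ of $\OB_1$.
\end{cor}

\begin{proof}
Apply Proposition \ref{rows} to one row along the plumbing arc, make a turn at the resulting cocore, and repeat.
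\end{proof}

\section{Reeb flows from deplumbing}\label{flow}

This section is devoted to the following statement.

\begin{prop}\label{deplumb}
Let $\OB^+$ be a basket on $\OB_1$. If $(\OB^+,\OB_2)$ is realized by a monotone cover, then $\OB_1$ and $\OB_2$ share a Reeb flow.
\end{prop}

The page $\Sigma_0$ of $\OB^+$ is a page of $\OB_1$ together with bands $h_1,\dots,h_k$. Let $a_j$ be an arc cutting across $h_j$. The first return map, in the direction of increasing $t$, has the form $\psi D_k\cdots D_1$. Here $\psi$ is supported in the page of $\OB_1$, and $D_j$ is a twist about a curve that runs once over $h_j$ and over no other band.

For the positive Hopf link $\{uv=0\}$, with fibration $t+s$, the return map turns the circles of the annulus through angles ranging from $0$ to $2\pi$. The image of a spanning arc becomes disjoint from that arc once its ends are moved slightly in the positive direction of the binding. This is where we use that the Hopf bands are positive. It follows that, after such a move, $\psi D_k\cdots D_1(a_j)=\psi D_k\cdots D_j(a_j)$ is disjoint from $a_l$ for all $l\le j$.

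Hence there are a small $w>0$ and disjoint thin rectangles $W_j(t)\subset\Sigma_t$, varying continuously for $-w\le t\le 2\pi$, such that:
\begin{itemize}
\item $W_j(0)$ is a neighborhood of $a_j$;
\item the ends of the rectangles move in the positive direction, inside $2k$ disjoint arcs of $B_1$;
\item $W_j(2\pi+t)\cap W_l(t)=\emptyset$ for $l\le j$ and $-w\le t\le0$.
\end{itemize}

\subsection*{The cocores}
For each $j$ we choose rows $R_0,R_1,\dots,R_n$ inside the rectangles $W_j(t)$, all following $a_j$ in the same direction. We omit $j$ from the notation. Let $p_i$ and $q_i$ be their initial and final points, ordered by the orientation of $B_1$. The right side of a row is the side of larger $s$ at its initial point, and of smaller $s$ at its final point.

Start with two parallel staircases in $W_j(0)$, the second to the right of the first. They are disjoint except that the last segment of the second is contained in the last segment of the first. After shrinking $w$, they persist for $|t|\le w$. Fix $w>w_1>\dots>w_k>w_{k+1}=0$. The first staircase gives $R_0$, with lifetime $[-w_j,w/2]$ and constant $c_0=0$. The second gives $R_1$, with lifetime $[w/4,w]$ and constant $c_1=w/8$. Then $R_0^\ve$ and $R_1^\ve$ are disjoint.

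Next take two disjoint parallel arcs in $W_j(t)$, a left one and a right one, varying continuously for $t\ge 3w/4$. Their four ends move in the positive direction and lie beyond $p_0$ and $q_0$. The left arc is to the left of $R_1$ while $R_1$ exists, and the right arc starts beyond $p_1$. By compactness there are rows $R_2,R_3,\dots,R_n$ which follow the left and right arcs alternately, such that two lifetimes overlap exactly when the rows are consecutive. We let the last lifetime end in the interval $(2\pi-w_j,2\pi-w_{j+1})$. Rows belonging to different $j$ are then disjoint.

Apply Proposition \ref{rows} to all these rows, with the $I_i$ nearly equal to the lifetimes and with $\ve$ very small. From now on we work in the new cover. Let $K_i=\bigcup_{t\in I_i}\kappa_i(t)$. The ends of these cocores lie in $2k$ disjoint arcs $J$ of $B_1$, two for each $j$. Near each $J$ we regard
$$\zeta=s-\ve t$$
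as a real function for $0\le t\le2\pi$. It has a constant value $\zeta_i$ on $K_i$.

For $i\geq1$ choose $\tau_i$ in the interior of $I_{i-1}\cap I_i$, with all these values different. The cocores $\kappa_{i-1}(\tau_i)$ and $\kappa_i(\tau_i)$ cut off a rectangle $E_i\subset\Sigma_{\tau_i}$. Its oriented boundary runs along $\kappa_{i-1}(\tau_i)$ starting from one end, which we call the \textit{foot} of $E_i$. The foot is at the final end for odd $i$ and at the initial end for even $i$. Our choices give two properties.
\begin{itemize}
\item[(i)] For $t>0$, each end of $\kappa_i(t)$ lies strictly beyond the corresponding end of $\kappa_0(0)$, and more than $2\pi\ve$ before the far end of its arc $J$.
\item[(ii)] Over the arc $J$ containing the foot of $E_i$, we have $\zeta_{i-1}\ge\zeta_l$ for all $l\le i$.
\end{itemize}
Indeed, $p_i$ exceeds all earlier initial points when $i$ is odd, and $q_i$ exceeds all earlier final points when $i\ge 2$ is even. The tie $q_0=q_1$ is resolved by $0=c_0<c_1<w/4$.

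\subsection*{The vector field}
The form $\lambda_0=(1-\rho^2)\,dt+\ve^{-1}\rho^2\,ds$ on $S^3$ has Reeb field $Y=\partial_t+\ve\partial_s$. We lift it in the usual way \cite{Go}. Take a complex normal coordinate $\xi$ along $C$, and put $\mu=g(|\xi|)\,d\arg\xi$, where $g(r)=r^2$ near $0$ and $g$ has very small support. Along the last tips $Y$ is tangent to $\Phi(C)$, and there we choose $\xi$ invariant under $Y$. For small $c>0$ the form $\lambda=\Phi^*\lambda_0+c\mu$ satisfies $d\lambda\wedge dt>0$ and $d\lambda\wedge ds>0$.

Let $X$ span $\ker d\lambda$, with $dt(X)=1$. It is adapted to both open books. It equals $Y$ near the bindings and near each $K_i$. In particular, it is tangent to the $K_i$. Choose $\rho_2<\rho_1<\rho_0<1$ so that the \textit{collar} $\{\rho\ge\rho_2\}$ misses the support of $\mu$. In the collar, $X$ preserves $\rho$ and $\zeta$.

\subsection*{The surface}
We build a $2$-chain $S$ from three kinds of pieces, all positively transverse to $X$ away from $B_1$.

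\textit{The sheets.} Widen $E_i$ by a band of small width $m$ along the outside of $\kappa_{i-1}(\tau_i)$. Cut the result back to $\rho\le\rho_1$, except that at the foot the band is kept as far as $\rho=\rho_0$. There it ends in a short edge $e_i$, given by $\zeta_{i-1}\le\zeta\le\zeta_{i-1}+m$. The rest of the boundary of this disk consists, in order, of:
\begin{itemize}
\item the \textit{outgoing side}, parallel to $\kappa_{i-1}$, which starts at $\zeta=\zeta_{i-1}+m$;
\item an arc of $\{\rho=\rho_1\}$, along which $s$ increases;
\item the \textit{returning side}, which lies on $\kappa_i$;
\item a second arc of $\{\rho=\rho_1\}$, along which $s$ increases;
\item an outward ray segment at $\zeta=\zeta_{i-1}$.
\end{itemize}
Let $f$ be a small function on the disk which has positive derivative along these five arcs and is linear on $e_i$. Push each point along $X$ for time $f$, and call the result the \textit{sheet} $F_i$. Along the five arcs of $\partial F_i$ the function $t$ increases. So does $s$, if $m$ is small compared with $\ve$ times the derivative of $f$. Along $e_i$, run from the start of the outgoing side, $t$ and $s$ increase while $\zeta$ decreases.

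\textit{The cut page.} Let $N_j\subset\Sigma_0$ be a thin neighborhood of $\kappa_0(0)$, called the $j$-th \textit{slit}. Each side of it runs inward along a ray just before $\kappa_0(0)$, passes close to the ramification point, and runs outward along a ray just beyond the other half of $\kappa_0(0)$. After a perturbation, $s$ increases along these sides. We take the width of the slit much smaller than $m$ and $\ve w$. The closure $\Sigma$ of $\Sigma_0-\bigcup N_j$ is isotopic to a page of $\OB_1$.

\textit{The helicoid.} Over each component of $B_1-\bigcup N_j$ choose a \textit{spiral} on the torus $\{\rho=\rho_0\}$, given by a function $t(s)$ with $dt/ds>1/\ve$. We require it to contain the edges $e_i$ lying over that component, to cross $\Sigma$, and to be closed or have its ends on $\Sigma_0$. Note that $\zeta$ decreases along it. Let $H$ be the union of the outward rays from the spirals.

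Put $S=\Sigma+H+\sum F_i$, where the sum runs over the sheets for all $j$. The boundaries cancel along $B_1$, along the rays at the ends of the spirals, and along the edges $e_i$. Away from $B_1$ we smooth these creases and the corners, keeping transversality to $X$. The boundary $L=\partial S$ is a link made of sides of slits, arcs of spirals, and boundaries of sheets. It misses $B_1\cup B_2$ and is nowhere tangent to $X$. Along $L$ the function $s$ increases and $t$ is nondecreasing. The only points where $L$ meets the interior of a piece are the positive crossings of the spirals with $\Sigma$.

The embedded surface $H\cup\bigcup F_i$ guides an isotopy from $\partial\Sigma$ to $L$, which carries the class of $\Sigma$ to that of $S$. So $L$ is the binding of an open book isotopic to $\OB_1$, whose pages are homologous to $S$.

\begin{defn}
A \textit{broken orbit} is a path of infinite length in $\{\rho\le\rho_0\}$ made of forward segments of $X$ and forward arcs of $L$.
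\end{defn}

\begin{lem}\label{broken}
Every broken orbit meets the interior of $\Sigma$ or of a sheet.
\end{lem}

\begin{proof}
Suppose that some broken orbit does not. Along it $t$ is nondecreasing. Segments of $X$ from $L$ to $L$ have length bounded below, and $t$ is nonconstant on each component of $L$, so $t\to\infty$. Each time the orbit reaches $\Sigma_0$ it must be in a slit. We show that if it is in $N_j$ at $t=0$, then it is not in any $N_l$ with $l\le j$ at $t=2\pi$. There are only $k$ slits, so this gives a contradiction.

We first follow the orbit past the sheets $F_1,\dots,F_n$ belonging to $j$. We claim that just before the time of $F_i$ it is in one of two places:
\begin{itemize}
\item[(a)] outside the collar and on $K_{i-1}$, or in the forward image of $N_j$ if $i=1$;
\item[(b)] in the collar, over one of the two arcs $J$ belonging to $j$, with $\zeta<m+\max_{l<i}\zeta_l$.
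\end{itemize}
This holds for $i=1$. In case (a) the orbit follows $X$ into the interior of $F_i$, which we have excluded. So consider case (b). In the collar, $\zeta$ does not increase along $X$ or along the spirals. By (ii), the orbit cannot reach the outgoing side of $F_i$ at the foot. It may join $\partial F_i$ elsewhere in the collar. The arcs of $\{\rho=\rho_1\}$ then raise $\zeta$ at most to $\max(\zeta_{i-1},\zeta_i)$, and the only way out of the collar is the returning side, which lies on $K_i$. Now $X$ is tangent to $K_i$, and outside the collar $K_i$ meets $L$ only in this returning side. This proves the claim for $i+1$.

So after the last sheet the orbit is on $K_n$, or in the collar over one of the arcs $J$. In the second case it lies beyond the end of the slit, by (i) and because $s$ increases along it. This remains true until a time later than $2\pi-w_j$. At that time the first cocores $\kappa_0$ of all indices $l\le j$ already exist. The orbit is therefore outside the thin neighborhoods of these cocores obtained by flowing the slits $N_l$ backward along $X$.

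It cannot enter these neighborhoods along $X$. Before $t=2\pi$ they meet $L$ only along the spirals, just before the ends of the slits. But the orbit arrives on the torus $\{\rho=\rho_0\}$ only from $N_j$ or at the foot of a sheet. On this torus $s$ increases, and by at most $2\pi\ve$ in total. By (i), the orbit does not reach those parts of the spirals. Hence it is not in $N_l$ at $t=2\pi$.
\end{proof}

We now change the flow near $L$ so that $L$ consists of periodic orbits.

\begin{lem}\label{jet}
There is a nowhere zero exact $2$-form $\omega$ whose kernel is spanned by a field $X'$ adapted to $(B_2,s)$ and to an open book $(L,\theta)$ isotopic to $\OB_1$.
\end{lem}

\begin{proof}
Near each component of $L$ choose coordinates $(x,y,z)$, with $z\in\mathbb R/2\pi\mathbb Z$ increasing along $L$. We can arrange that $X=\partial_y$, that $d\lambda=dz\wedge dx$, and that the piece of $S$ adjacent to $L$ is $\{y=0,\ x\ge0\}$. For small $r$ choose two functions of $(x,y)$.
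\begin{itemize}
\item $G$ equals $x$ outside the disk of radius $r/2$. Near the origin it is $x^2+y^2$ plus a constant, and $G_x>0$ on the positive $x$-axis.
\item $b$ is positive on the open disk of radius $r$ and zero outside it. It is a large constant on the disk of radius $r/2$.
\end{itemize}
In the tube of radius $r$ put
$$\omega=dz\wedge dG+b\,dx\wedge dy,\qquad X'=-G_y\partial_x+G_x\partial_y+b\,\partial_z,$$
and elsewhere put $\omega=d\lambda$ and $X'=X$. We use the same $b$ for all components. Then the class of $\omega$ is dual to a multiple of $[L]=0$, so $\omega$ is exact. For large $b$ we have $ds(X')>0$, and $X'$ is positively transverse to all pieces of $S$ away from $L\cup B_1$.

We claim that for small $r$ every forward orbit of $X'$ outside $L\cup B_1$ crosses $S$. Otherwise take orbits that do not, for a sequence $r\to0$. They stay near $\{\rho\le\rho_0\}$, because the other orbits follow $Y$ and cross $\Sigma$. Outside the tube they follow $X$. Inside it $z$ increases, so they follow forward arcs of $L$, and $z\to\infty$ if they never leave. The time between two visits to the tube is bounded below. Hence a subsequence converges to a broken orbit. By Lemma \ref{broken} this broken orbit crosses the interior of a piece of $S$ after its starting point, and then so do the nearby orbits of $X'$. This proves the claim.

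The rest is the averaging argument of Schwartzman \cite{Sc}. The flow is a rigid rotation in small invariant tubes about $L$ and $B_1$, where the time between crossings of $S$ is bounded. By compactness it is bounded everywhere. Let $\nu$ be a closed $1$-form on $M-L$ dual to $2\pi[S]$. Near each component of $L$ we take it equal to $d\arg(x+iy)$ plus an integer multiple of $dz$. Its integral over an orbit segment differs by a bounded amount from $2\pi$ times the number of crossings. So there is a $T$ such that the integral over every orbit segment of duration $T$ is at least $1$. This includes the segments in $B_1$, by continuity.

Average $\nu$ along the flow for time $T$. The result is cohomologous to $\nu$, equal to $\nu$ near $L$, and at least $1/T$ on $X'$. It is therefore $d\theta$ for an open book $(L,\theta)$ to which $X'$ is adapted. The pages are homologous to $S$, and fibrations with homologous fibers are isotopic \cite{Th}. So $(L,\theta)$ is isotopic to $\OB_1$.
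\end{proof}

\begin{proof}[Proof of Proposition \ref{deplumb}]
We follow the construction of \cite{TW}. Write $\omega=d\lambda'$ and choose a volume form $\Omega$ with $\iota_{X'}\Omega=\omega$. Let $f_1$ and $f_2$ be nondecreasing functions of the distance to $L$ and to $B_2$. Each is the square of the distance near its link and equals $1$ outside a very thin tube. Put
$$\beta=f_1\,d\theta+f_2\,ds,\qquad \alpha=\lambda'+K\beta .$$
The form $\beta$ is smooth and $\beta(X')>0$. Define $V$ by $\iota_V\Omega=d\beta$. It vanishes outside the tubes. In the tube about either binding, it is a nonnegative multiple of a field tangent to the pages of that binding and nearly parallel to the binding. Each binding is positively transverse to the other pages. Therefore $d\theta(V)\ge0$, $ds(V)\ge0$, and $\beta(V)\ge c|V|$ for some $c>0$.

The kernel of $d\alpha$ is spanned by $X'+KV$, and
$$\alpha(X'+KV)=\lambda'(X')+K\beta(X')+K\bigl(\lambda'(V)+K\beta(V)\bigr).$$
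This is positive for large $K$. So $\alpha$ is a positive contact form. Its Reeb field is a positive multiple of $X'+KV$, which is adapted to $(L,\theta)$ and to $(B_2,s)$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (1). By Theorem \ref{giroux} there is a common positive stabilization $\OB$ of $\OB_1$ and $\OB_2$. By Lemma \ref{base} and Corollary \ref{stab}, the pair $(\OB,\OB_1)$ is realized by a monotone cover. By Lemma \ref{basket}, some positive stabilization $\OB^+$ of $\OB$ is a basket on $\OB_1$. It is also a positive stabilization of $\OB_2$, so Lemma \ref{base} and Corollary \ref{stab} show that $(\OB^+,\OB_2)$ is realized. Proposition \ref{deplumb} now gives (2). Clearly (2) implies (3).

Assume (3), and let $X$ be adapted to $(B_1,\theta_1)$ and $(B_2,\theta_2)$. Choose contact forms $\lambda_0$ and $\lambda_1$ whose Reeb fields are adapted to $\OB_1$ and $\OB_2$, respectively. Let $f_1$ and $f_2$ be cutoff functions as above, for very thin tubes about $B_1$ and $B_2$. For $0\le\tau\le1$ put
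$$\beta_\tau=(1-\tau)\bigl(f_1\,d\theta_1+(1-f_1)\,d\theta_2\bigr)+\tau\bigl(f_2\,d\theta_2+(1-f_2)\,d\theta_1\bigr).$$
These are smooth forms, positive on $X$, and closed outside the tubes. In the tube about $B_1$,
$$d\beta_\tau=(1-\tau)\,df_1\wedge(d\theta_1-d\theta_2),\qquad \beta_\tau\wedge d\beta_\tau=(1-\tau)\,df_1\wedge d\theta_1\wedge d\theta_2,$$
and similarly about $B_2$. Thus $\beta_\tau\wedge d\beta_\tau\ge c\,|d\beta_\tau|$ for some $c>0$.

Fix $\tau$. Outside the tubes, take a vector field tangent to their boundary on which $\beta_\tau=1$. Its flow permutes the leaves of $\ker\beta_\tau$ transitively, so every leaf reaches all the tubes. Hence any point is joined, by a path tangent to $\ker\beta_\tau$, to a point where $\beta_\tau$ is contact. Follow this path, go around a small positively transverse loop, come back, and perturb. This gives a contractible, positively transverse closed curve through the given point. As in \cite{Su},  a finite sum of Thom forms of such curves is an exact form $d\lambda$ with $\beta_\tau\wedge d\lambda>0$.

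This inequality is open in $\tau$ and convex in $\lambda$. Since the tubes are thin, $\lambda_0$ and $\lambda_1$ satisfy it at $\tau=0$ and $\tau=1$. A partition of unity extends them to a smooth family $\lambda_\tau$ satisfying it for all $\tau$. For large $K$ all the forms $K\beta_\tau+\lambda_\tau$ are contact. At $\tau=0$ and $\tau=1$ their Reeb fields are adapted to $\OB_1$ and $\OB_2$, respectively. Gray's stability theorem gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
By Eliashberg \cite{E1,E2}, $S^3$ has a unique positive tight contact structure, and its overtwisted structures are classified by the Hopf invariant. By Hedden \cite{He}, a fibered link supports the tight structure exactly when it is strongly quasipositive. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{states}]
Removing a duplicated edge of the state graph deplumbs a Hopf band \cite{GNS}, whose sign is that of the crossing. So $S_\sigma$ is obtained from a disk by plumbing Hopf bands, exactly $b(\sigma)$ of which are negative. A plumbing supports the connected sum of the contact structures of its summands \cite{To}. Hence $S_\sigma$ supports the connected sum of $b(\sigma)$ copies of the structure of the negative Hopf link. Each copy changes the Hopf invariant by one \cite{GG}, so this structure determines $b(\sigma)$ and is determined by it. Theorem \ref{main} completes the proof.
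\end{proof}

\begin{thebibliography}{99}

\bibitem{BEV} K. Baker, J. Etnyre, J. Van Horn-Morris, \textit{Cabling, contact structures and mapping class monoids}, J. Differential Geom. 90 (2012).

\bibitem{Bo} B. Bode, \textit{Braided open book decompositions in $S^3$}, Rev. Mat. Iberoam. 39 (2023).

\bibitem{BH} B. Bode, C.-S. Hsueh, \textit{Mutual arc presentations and braided open books}, arXiv:2511.21837.

\bibitem{BHH} J. Breen, K. Honda, Y. Huang, \textit{The Giroux correspondence in arbitrary dimensions}, preprint (2023).

\bibitem{E1} Y. Eliashberg, \textit{Classification of overtwisted contact structures on 3-manifolds}, Invent. Math. 98 (1989).

\bibitem{E2} Y. Eliashberg, \textit{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier 42 (1992).

\bibitem{Fr} D. Fried, \textit{The geometry of cross sections to flows}, Topology 21 (1982).

\bibitem{FKP} D. Futer, E. Kalfagianni, J. Purcell, \textit{Guts of surfaces and the colored Jones polynomial}, Lecture Notes in Math. 2069, Springer, 2013.

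\bibitem{Ga} D. Gabai, \textit{The Murasugi sum is a natural geometric operation}, Contemp. Math. 20 (1983).

\bibitem{Gh} \'E. Ghys, \textit{Right-handed vector fields \& the Lorenz attractor}, Jpn. J. Math. 4 (2009).

\bibitem{GNS} D. Gir\~ao, J. M. Nogueira, A. Salgueiro, \textit{Fiber surfaces from alternating states}, arXiv:1506.05701.

\bibitem{Gi} E. Giroux, \textit{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proc. ICM Beijing 2002, Vol. II.

\bibitem{GG} E. Giroux, N. Goodman, \textit{On the stable equivalence of open books in three-manifolds}, Geom. Topol. 10 (2006).

\bibitem{Go} J. Gonzalo, \textit{Branched covers and contact structures}, Proc. Amer. Math. Soc. 101 (1987).

\bibitem{He} M. Hedden, \textit{Notions of positivity and the Ozsv\'ath--Szab\'o concordance invariant}, J. Knot Theory Ramifications 19 (2010).

\bibitem{LV} J. Licata, V. V\'ertesi, \textit{The Giroux correspondence in dimension 3}, preprint (2024).

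\bibitem{MM} J. M. Montesinos-Amilibia, H. R. Morton, \textit{Fibred links from closed braids}, Proc. London Math. Soc. 62 (1991).

\bibitem{MR} H. R. Morton, M. Rampichini, \textit{Mutual braiding and the band presentation of braid groups}, arXiv:math/9907017.

\bibitem{Ru} L. Rudolph, \textit{Mutually braided open books and new invariants of fibered links}, Contemp. Math. 78 (1988).

\bibitem{Sc} S. Schwartzman, \textit{Asymptotic cycles}, Ann. of Math. 66 (1957).

\bibitem{St} J. Stallings, \textit{Constructions of fibred knots and links}, Proc. Sympos. Pure Math. 32 (1978).

\bibitem{Su} D. Sullivan, \textit{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976).

\bibitem{Th} W. Thurston, \textit{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. 59 (1986).

\bibitem{TW} W. Thurston, H. Winkelnkemper, \textit{On the existence of contact forms}, Proc. Amer. Math. Soc. 52 (1975).

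\bibitem{To} I. Torisu, \textit{Convex contact structures and fibered links in 3-manifolds}, Internat. Math. Res. Notices (2000).

\end{thebibliography}

\end{document}
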